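\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\ep}{\varepsilon}
\newcommand{\half}{\tfrac12}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\dd}{\,{\rm d}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title{Global existence and non-uniqueness of admissible weak solutions to the full Euler system in 1D for arbitrary finite energy data}
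\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textbf{Abstract:} Whether the one-dimensional full Euler system has global entropy solutions for large initial data is a classical question, and so is the question of their uniqueness. We answer both for an ideal gas on the circle, in the class of finite energy solutions. Every datum with finite mass, energy and entropy has a global weak solution which conserves mass, momentum and energy locally and satisfies the entropy inequality. No smallness, regularity or absence of vacuum is assumed. The solution is unique if and only if the datum is constant. On the line, for adiabatic exponents below $3$, we construct infinitely many global solutions for all bounded, vacuum-free, non-isothermal data which are constant near $\pm\infty$. The solutions are in general unbounded, and they show that weak-strong uniqueness fails in this class already in one space dimension.

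\tableofcontents

\section{Introduction}

The subject of this paper is the full Euler system in one space dimension,
\begin{equation}\label{eq:euler}
\begin{split}
\partial_t\vr+\partial_x(\vr v)&=0,\\
\partial_t(\vr v)+\partial_x(\vr v^2+p)&=0,\\
\partial_t\big(\half\vr v^2+c_vp\big)+\partial_x\big[\big(\half\vr v^2+(c_v+1)p\big)v\big]&=0.
\end{split}
\end{equation}
The density $\vr$, the velocity $v$ and the pressure $p$ depend on $t>0$ and $x\in D$, where $D$ is the circle $\T=\R/\mathbb Z$ or the line $\R$. The gas is ideal, with specific heat $c_v>0$, adiabatic exponent $\gamma=1+1/c_v$ and temperature $\vt=p/\vr$. We prescribe initial data
\begin{equation}\label{eq:initial}
(\vr,v,p)(0,\cdot)=(\vr^0,v^0,p^0),
\end{equation}
and call a weak solution \emph{admissible} if
\begin{equation}\label{eq:entropy}
\partial_t(\vr s)+\partial_x(\vr sv)\ge0,\qquad s=s(\vr,p)=\log\frac{p^{c_v}}{\vr^{c_v+1}}.
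\end{equation}

Global admissible weak solutions exist for data of small total variation by Glimm's theorem \cite{Glimm}. Liu \cite{Liu} and Temple \cite{Temple} allowed large variation provided $\gamma$ is correspondingly close to $1$. Arbitrarily large data can be handled for the reduced $2\times2$ models. We refer to Nishida \cite{Nishida} for the isothermal system, to DiPerna \cite{DiPerna} and Lions, Perthame and Souganidis \cite{LPS} for the isentropic one, and to \cite{LW,CP} for isentropic solutions of merely finite energy. Neither the variation estimates nor the compactness arguments of these works are available for \eqref{eq:euler}, and the large data problem has remained open, see for instance \cite{Lu}.

On the side of uniqueness, the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DLSz1,DLSz2} showed that the entropy inequality is insufficient in two or more dimensions. Chiodaroli, De Lellis and Kreml \cite{CDK} found isentropic Riemann data with infinitely many bounded admissible solutions. For the full system, Al Baba, Klingenberg, Kreml, M\'acha and Markfelder \cite{ABKKMM} proved the same whenever the self-similar solution has two shocks, and they proposed to classify all Riemann data according to uniqueness. One shock is in fact enough \cite{KKMM}. These constructions need the second space variable. Convex integration in one dimension is recent. Chen, Vasseur and Yu \cite{CVY} treated certain $2\times2$ systems without an entropy inequality. Krupa \cite{Krupa} obtained non-unique entropy solutions of the $p$-system with a specially designed pressure, and Lorent and Peng \cite{LP} did so for general non-degenerate pressures. The last two results concern particular Riemann data.

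Convex integration can also serve as an existence method, as Wiedemann \cite{Wiedemann} observed for the incompressible Euler equations. For those equations, energy admissible solutions are now known to exist for all $L^2$ data \cite{Adm}, see also \cite{CZZ}. For the isentropic system in two and three dimensions, Boutros and Markfelder \cite{BM} obtained global admissible solutions for a dense set of data.

We settle both questions for \eqref{eq:euler} on the circle, in the class of solutions which have finite energy and locally integrable fluxes. \emph{Every datum with finite mass, energy and entropy has a global admissible weak solution, and every non-constant datum has infinitely many.} A second theorem treats bounded data on the line. It implies that, for $\gamma<3$, every non-trivial wave pattern in the classification of \cite{ABKKMM} is non-unique in our class, even among one-dimensional solutions.

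The choice of class matters. Our solutions are in general unbounded, their specific entropy need not be bounded below, and they need not agree with a classical solution when one exists. We prove nothing about the existence of bounded or $BV$ solutions, or of solutions obeying the minimum entropy principle.

The main obstacle in one dimension is the div-curl lemma. In a weak limit of uniformly bounded solutions it forces the entropy to travel with the mass, so that entropy cannot cross particle paths. We find that this constraint disappears in the energy class. A thin layer of cold, very dense gas moving through the fluid can carry a fixed amount of negative entropy together with negligible mass, momentum and energy. A thin layer behind a very strong shock likewise carries only an energy flux. Hence both fluxes become free variables of the relaxed problem, and only the \emph{total} energy and entropy remain constrained. Any temperature difference can then drive a heat engine, which supplies the energy needed for convex integration. Finally, a rigidity theorem shows that every non-constant datum on the circle makes such energy available at arbitrarily small times.

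We use the subsolution framework of \cite{DLSz1,DLSz2} and laminates as in \cite{MS}. Laminates with atoms escaping to infinity go back to Faraco \cite{Faraco}, see also \cite{AFS}. Our approximation scheme is von Neumann's particle chain \cite{vN}, and the device of restarting a generalized solution is familiar from semiflow selection \cite{BFH}.

Section \ref{s:prelim} collects two classical ingredients, and Section \ref{s:main} contains the definitions and results. In Section \ref{s:exis} we show that one subsolution yields infinitely many admissible weak solutions. Subsolutions are constructed on the circle in Section \ref{s:circle} and on the line in Section \ref{s:line}.

\section{The entropy and the isothermal system}\label{s:prelim}

We write
\[
\Sigma(\vr,p)=\vr\,s(\vr,p)=c_v\vr\log\frac p\vr-\vr\log\vr,
\]
and set $\Sigma(0,p)=0$ for $p\ge0$ and $\Sigma(\vr,0)=-\infty$ for $\vr>0$. This function is concave and upper semicontinuous on $[0,\infty)^2$. In the open quadrant it is strictly concave and strictly increasing in $p$. Moreover
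\begin{equation}\label{eq:Sbound}
\Sigma(\vr,p)\le c_vp-\vr\log\vr\le c_vp+1.
\end{equation}
If $\int_\T\vr=1$ and $\vr\log\vr$ and $p$ are integrable, Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\int_\T\Sigma(\vr,p)\le c_v\log\int_\T p-\int_\T\vr\log\vr,
\end{equation}
with equality only if $p$ is a constant multiple of $\vr$.

In Section \ref{s:line} we use Nishida's theorem in the following form.

\begin{propo}\label{p:nishida}
Let $\bar\vt>0$. Consider initial data of bounded variation on $\R$ which are constant near $\pm\infty$ and have density bounded away from zero. Then the system
\[
\partial_t\vr+\partial_x(\vr v)=0,\qquad\partial_t(\vr v)+\partial_x(\vr v^2+\bar\vt\vr)=0
\]
has a global weak solution in $C([0,\infty);L^1_{\rm loc})$ with $\vr,1/\vr,v\in L^\infty((0,\infty)\times\R)$. It equals the end states for $|x|\ge C(1+t)$ and satisfies
\[
\partial_t\big(\half\vr v^2+\bar\vt\vr\log\vr\big)+\partial_x\big[\big(\half\vr v^2+\bar\vt\vr\log\vr+\bar\vt\vr\big)v\big]\le0.
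\]
\end{propo}

See \cite{Nishida}, and \cite{PRV} for Eulerian coordinates. The last two properties hold for limits of Glimm's scheme in general \cite{Dafermos}.

\section{Main results}\label{s:main}

To a state $(\vr,v,p)$ we associate $m=\vr v$, $E=\half\vr v^2+c_vp$, $S=\Sigma(\vr,p)$ and
\[
\bU=(\vr,m,E,S),\qquad\bJ=\big(m,\ \vr v^2+p,\ (E+p)v,\ Sv\big).
\]
The superscript $0$ refers to the initial datum.

\begin{definition}\label{d:sol}
A measurable triple $(\vr,v,p)$ with $\vr,p\ge0$ is an admissible weak solution of \eqref{eq:euler}--\eqref{eq:initial} if $\bU$ and $\bJ$ are locally integrable in $(0,\infty)\times D$, the relations \eqref{eq:euler} and \eqref{eq:entropy} hold there in the sense of distributions, and
\begin{equation}\label{eq:attain}
\operatorname*{ess\,lim}_{t\to0}\int_D\bU(t,x)\varphi(x)\dd x=\int_D\bU^0\varphi\dd x\qquad\text{for all }\varphi\in C_c^\infty(D).
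\end{equation}
\end{definition}

\begin{definition}
A finite energy datum on $\T$ is a measurable triple $(\vr^0,v^0,p^0)$ such that $\vr^0,p^0\ge0$, $\int\vr^0>0$, $\bU^0\in L^1(\T)$, and $p^0=0$ wherever $\vr^0=0$.
\end{definition}

\begin{theorem}\label{t:circle}
Let $c_v>0$ and let $(\vr^0,v^0,p^0)$ be a finite energy datum on $\T$.
\begin{itemize}
\item[(i)] If the datum is constant, the constant solution is the only admissible weak solution.
\item[(ii)] Otherwise there are infinitely many admissible weak solutions on $(0,\infty)\times\T$ with $\vr,p>0$ almost everywhere and $\bU\in L^\infty(0,\infty;L^1(\T))$. For every $T>0$, infinitely many of them differ on $(0,T)$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{t:line}
Let $c_v>\frac12$. Let $(\vr^0,v^0,p^0)\in L^\infty(\R)$ be constant near $-\infty$ and near $+\infty$, with $\vr^0$ and $p^0$ bounded away from zero. Assume that $\vt^0=p^0/\vr^0$ is not constant. Then there are infinitely many admissible weak solutions on $(0,\infty)\times\R$ such that, for every $T>0$, the functions $\bU-\bU^0$ and $\bJ-\bJ^0$ are integrable on $(0,T)\times\R$ and vanish there for large $|x|$.
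\end{theorem}

\begin{corollary}\label{c:riemann}
Let $c_v>\frac12$. Every non-constant Riemann problem whose self-similar solution contains no vacuum has infinitely many admissible weak solutions with the properties in Theorem \ref{t:line}.
\end{corollary}

Indeed, the temperature changes across every shock, rarefaction wave and contact discontinuity. So we may follow the self-similar solution up to any positive time and then apply Theorem \ref{t:line}.

\begin{remark}
In Theorem \ref{t:line} the fluxes are integrable down to $t=0$, so the usual integral identities hold for test functions which do not vanish initially. In Theorem \ref{t:circle} even $\bJ^0$ may fail to be integrable, and we only assert integrability of $\bJ$ on $(\tau,T)\times\T$ for $0<\tau<T$.
\end{remark}

\begin{remark}
A Lipschitz solution is unique among admissible solutions with values in a compact subset of $\{\vr>0,\,p>0\}$, see \cite{Dafermos}. It is also unique among solutions of the renormalized entropy inequalities \cite{BF}. Theorem \ref{t:circle}(ii) is therefore false in either of these smaller classes.
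\end{remark}

\section{From one subsolution to infinitely many admissible weak solutions}\label{s:exis}

We consider vectors $z=(\vr,m,K,P,S,F,G)\in\R^7$, put $E=\half K+c_vP$ and $\bU=(\vr,m,E,S)$, and study the linear system
\begin{equation}\label{eq:lin}
\partial_t\vr+\partial_xm=0,\quad\partial_tm+\partial_x(K+P)=0,\quad\partial_tE+\partial_xF=0,\quad\partial_tS+\partial_xG=0.
\end{equation}
For $\vr,P>0$ let $v=m/\vr$ and define the four defects
\[
k=K-\frac{m^2}{\vr},\qquad g=\Sigma(\vr,P)-S,\qquad a=F-(E+P+k)v,\qquad b=G-Sv.
\]
They are Galilean invariant, and $k$ and $g$ are concave. Within $\{\vr,P>0\}$ we set
\[
\cU=\{k>0,\ g>0\},\qquad\cB=\{k=0,\ g>0\},\qquad\cK=\{k=g=a=b=0\}.
\]
The set $\cU$ is open and convex and does not restrict $F$ and $G$. The set $\cK$ is the graph of a continuous function of $(\vr,m,S)\in(0,\infty)\times\R^2$, so it is relatively closed in $\{\vr>0\}$. A solution of \eqref{eq:lin} with values in $\cK$ solves \eqref{eq:euler} with $p=P$ and satisfies \eqref{eq:entropy} with equality. For $z\in\cB$ let $\hat z$ be the point of $\cK$ with the same $(\vr,m,K,P)$.

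Let $\Lambda$ be the cone of all $\bar z$ which satisfy, for some speed $\lambda\in\R$,
\begin{equation}\label{eq:RH}
\bar m=\lambda\bar\vr,\qquad\bar K+\bar P=\lambda\bar m,\qquad\bar F=\lambda\bar E,\qquad\bar G=\lambda\bar S.
\end{equation}
A \emph{laminate with barycenter $z$} is a probability measure obtained from the Dirac mass at $z$ by finitely many splittings. Each splitting replaces an atom by two atoms with the same total weight and barycenter, whose positions differ by an element of $\Lambda$. Translations and homotheties map laminates to laminates. With $|\cdot|$ the $\ell^1$ norm, we define a metric and a cost by
\[
d(z,z')=|z-z'|+|\log\vr-\log\vr'|,\qquad
\cD(z)=\inf_\nu\int\big(d(z,z')+2|z'-\hat z'|\big)\dd\nu(z').
\]
Here $z\in\cU$, and the infimum is over all laminates with barycenter $z$ and support in $\cB$.

\begin{definition}\label{d:sub}
A subsolution is a locally integrable solution $z$ of \eqref{eq:lin} in $(0,\infty)\times D$, together with a non-empty open set $\Omega\subset(0,\infty)\times D$, such that:
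\begin{enumerate}
\item $z$ is continuous on $\Omega$ with values in $\cU$, and $z\in\cK$ almost everywhere outside $\Omega$;
\item $\cD(z)\mathbf 1_\Omega$ is locally integrable in $(0,\infty)\times D$;
\item $\bU\in L^\infty(0,T;L^1_{\rm loc}(D))$ for all $T$, and \eqref{eq:attain} holds.
\end{enumerate}
\end{definition}

\subsection{Sufficient condition for existence and non-uniqueness}

\begin{theorem}\label{t:ci}
Let $z$ be a subsolution. Then there are solutions $z'$ of \eqref{eq:lin} with values in $\cK$ which equal $z$ outside $\Omega$, have property 3 of Definition \ref{d:sub}, and satisfy
\begin{equation}\label{eq:L1}
\iint_{\{t<T\}}|z'-z|\le\iint_{\Omega\cap\{t<2T\}}\big(\cD(z)+1\big)\qquad\text{for all }T>0.
\end{equation}
They are admissible weak solutions. Infinitely many of them differ on $(0,T)$ whenever $\Omega$ meets $\{t<T\}$.
\end{theorem}

The geometric input is the next proposition, which is proved in Section \ref{ss:lam}.

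\begin{propo}\label{p:lam}
\begin{itemize}
\item[(i)] $\cD$ is finite and upper semicontinuous on $\cU$, and $\cD(z)\ge d(z,\cK)$.
\item[(ii)] For $z\in\cU$ and $\ep>0$ there is a laminate $\nu$ with barycenter $z$ and support in $\cU$ such that
\[
\int d(z,\cdot)\dd\nu<\cD(z)+\ep,\qquad\int\cD\dd\nu<\ep.
\]
\item[(iii)] If $z\in\cU$ satisfies
\begin{equation}\label{eq:star}
g\ge\frac{\vr k}{P}\Big(2+\frac kP\Big),
\end{equation}
then $\cD(z)\le C(1+|F|+|G|)$. The constant is uniform for $(\vr,m,K,P,S)$ in compact subsets of $\{\vr,P>0\}$.
\end{itemize}
\end{propo}

\begin{proof}[Proof of Theorem \ref{t:ci}]
\emph{Step 1: realizing a laminate.} For arbitrary smooth functions $\Phi,\Psi,\Xi$, the vector
\[
w=\big(\Phi_{xxx},\ -\Phi_{txx},\ \Phi_{ttx}-\Psi_x,\ \Psi_x,\ \Xi_x,\ -\half\Phi_{ttt}-(c_v-\half)\Psi_t,\ -\Xi_t\big)
\]
solves \eqref{eq:lin}. Let $z_0=\theta z_1+(1-\theta)z_2$, where $z_1,z_2\in\cU$ and $\bar z=z_1-z_2$ satisfies \eqref{eq:RH}. Take a smooth $1$-periodic function $H$ such that $H'''$ has values in $[-\theta,1-\theta]$, and equals $1-\theta$ and $-\theta$ on intervals of length close to $\theta$ and $1-\theta$ respectively. Let $\chi$ be a cut-off function in the unit square, and put
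\[
\Phi=n^{-3}\bar\vr\,\chi\,H\big(n(x-\lambda t)\big),\qquad(\Psi,\Xi)=n^{-1}(\bar P,\bar S)\,\chi\,H''\big(n(x-\lambda t)\big).
\]
Then $w=\chi H'''\bar z+O(1/n)$, with no error in the interior of $\{\chi=1\}$. The construction can be repeated in small squares on which $z_0+w$ equals $z_1$ or $z_2$.

Consequently, for a laminate $\nu$ with barycenter $z_0$ and support in $\cU$, there is a smooth solution $w$ of \eqref{eq:lin}, compactly supported in the unit square, with two properties. The values of $z_0+w$ lie in a fixed compact neighbourhood in $\cU$ of the convex hull of $\operatorname{supp}\nu$. Each atom is attained on a set whose measure is as close to its weight as we wish. Since $\cD$ is bounded on compact subsets of $\cU$, Proposition \ref{p:lam}(ii) gives for all $z_0\in\cU$ and $\ep>0$ such a $w$ with
\begin{equation}\label{eq:unit}
\iint d(z_0,z_0+w)<\cD(z_0)+\ep,\qquad\iint\cD(z_0+w)<\ep.
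\end{equation}

\emph{Step 2: one square.} Let $Q$ be a closed square and $z:Q\to\cU$ continuous. We claim that for every $\ep>0$ there is a smooth solution $w$ of \eqref{eq:lin}, supported in the interior of $Q$, with $z+w\in\cU$ and
\begin{equation}\label{eq:step}
\iint_Qd(z,z+w)\le\iint_Q\cD(z)+2\ep|Q|,\qquad\iint_Q\cD(z+w)\le2\ep|Q|.
\end{equation}
Let $y$ be an interior Lebesgue point of the bounded function $\cD\circ z$. Take $w$ from \eqref{eq:unit} with $z_0=z(y)$ and rescale it to a square $Q'$ centered at $y$. If $Q'$ is small, then $z+w\in\cU$ on $Q'$ and
\[
\iint_{Q'}d(z,z+w)\le\iint_{Q'}\big(\cD(z)+2\ep\big),\qquad\iint_{Q'}\cD(z+w)\le\ep|Q'|.
\]
The second bound follows from upper semicontinuity and Fatou's lemma. By Vitali's theorem, finitely many disjoint squares of this kind cover $Q$ up to a set of arbitrarily small measure. This proves \eqref{eq:step}.

Iterating with $\ep_j=2^{-j-3}$, $j\ge0$, we get functions $z_0=z,z_1,z_2,\dots$ with
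\[
\sum_j\iint_Qd(z_j,z_{j+1})\le\iint_Q\big(\cD(z)+1\big),\qquad\iint_Qd(z_j,\cK)\to0.
\]
Hence $z_j$ and $\log\vr_j$ converge in $L^1(Q)$. The limit $z+w_Q$ has positive density and lies in $\cK$ almost everywhere. Extended by zero, $w_Q$ solves \eqref{eq:lin}, and $\|w_Q\|_{L^1}\le\iint_Q(\cD(z)+1)$.

\emph{Step 3: the whole domain.} Fix $\delta\in(0,\half)$. Write $\Omega$ as a countable union of closed squares with disjoint interiors, each with side at most $\delta\min\{t,1\}$ at all of its points. Put $z'=z+\sum_Qw_Q$. The series converges in $L^1_{\rm loc}$ by property 2, and \eqref{eq:L1} holds.

Since $w_Q$ is a compactly supported solution of \eqref{eq:lin}, $\bU'$ and $\bU$ have the same integral over almost every time slice $Q_t$ of $Q$. We have $\vr',E'\ge0$ and $|m'|\le\vr'+E'$, and $S'\le E'+1$ by \eqref{eq:Sbound}. It follows that
\begin{equation}\label{eq:slice}
\int_{Q_t}|\bU'|\le C\int_{Q_t}(1+|\bU|).
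\end{equation}
Therefore $|\int(\bU'-\bU)(t)\varphi|\le C_{\varphi,T}\,\delta\min\{t,1\}$ for $\varphi\in C_c^\infty(D)$ and almost all $t<T$. This gives property 3 for $z'$. It also shows that $\bU'\to\bU$ in the sense of distributions as $\delta\to0$.

If only finitely many of these solutions differed on $(0,T)$, one of them would satisfy $\bU'=\bU$ there. But $S=\Sigma\big(\vr,(E-m^2/2\vr)/c_v\big)$ on $\cK$, whereas $S$ is strictly smaller than this expression on $\cU$. So $\Omega$ could not meet $\{t<T\}$.
\end{proof}

\subsection{Explicit laminates}\label{ss:lam}

We need two families of segments. The first removes the defect $k$ when it is small.

\begin{lemma}\label{l:k}
Proposition \ref{p:lam}(iii) holds. Moreover, for every $z_0\in\cB$,
\begin{equation}\label{eq:limsup}
\limsup_{\cU\ni z\to z_0}\cD(z)\le2|z_0-\hat z_0|.
\end{equation}
\end{lemma}

\begin{proof}
Given $z\in\cU$, let $\bar z\in\Lambda$ be determined by
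\[
\lambda=v+\sqrt{P/\vr},\qquad\bar\vr=\vr,\qquad\bar P=P,\qquad\bar S=\Sigma(\vr,P)-\vr.
\]
For $\xi>-1$ the point $z+\xi\bar z$ has positive density and pressure, and its first two defects are
\[
k(\xi)=k-\frac{P\xi^2}{1+\xi},\qquad g(\xi)=g-\vr\big((1+\xi)\log(1+\xi)-\xi\big)\ge g-\vr\xi^2.
\]
The function $k(\xi)$ has two zeros $\xi_-<0<\xi_+$. The numbers $1+\xi_\pm$ have product $1$ and sum $2+k/P$. Hence $\xi_\pm^2<\frac kP(2+\frac kP)$. Under \eqref{eq:star}, both points $z+\xi_\pm\bar z$ therefore belong to $\cB$. Using this two-point laminate in the definition of $\cD$ gives (iii). If $z\to z_0\in\cB$, then \eqref{eq:star} eventually holds and $\xi_\pm\to0$, which gives \eqref{eq:limsup}.
\end{proof}

The second family describes a layer which moves with speed $V$ relative to the gas and compresses it by the factor $1/q$. For $z\in\cU$, $q\in(0,1)$ and $V\in\R$, put $\lambda=v+V$ and define $z^*$ by
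\begin{gather*}
\vr^*=\vr/q,\qquad v^*=v+(1-q)V,\qquad K^*=\vr^*(v^*)^2,\qquad P^*=P+k+(1-q)\vr V^2,\\
S^*=\Sigma(\vr^*,P^*)-1,\qquad F^*=F+\lambda(E^*-E),\qquad G^*=G+\lambda(S^*-S).
\end{gather*}
Then $z^*\in\cB$. In the frame moving with speed $\lambda$ the two velocities are $-V$ and $-qV$. In that frame one checks that all four fluxes of $z$ and $z^*$ agree, so that $z^*-z\in\Lambda$, and that
\begin{equation}\label{eq:ab}
\begin{split}
a^*&=a+\half(1-q)\big((2c_v+1)q-1\big)\vr V^3+\Big((c_v+1)\big(q(P+k)-P\big)-\tfrac32k\Big)V,\\
b^*&=b+(qS^*-S)V.
\end{split}
\end{equation}
We also note that $|z^*-\hat z^*|\le1+|v^*|+|a^*|+|b^*|$. For $\mu>0$, the point $z$ splits into
\begin{equation}\label{eq:split}
z^\circ=z-\mu(z^*-z)\ \text{ with weight }\frac1{1+\mu}\qquad\text{and}\qquad z^*\ \text{ with weight }\frac\mu{1+\mu}.
\end{equation}
Let $e_S,e_F,e_G$ be the coordinate vectors belonging to $S,F,G$.

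\begin{lemma}\label{l:layer}
Let $z\in\cU$. Let $w=\beta e_F$ with $\beta\in\R$, or $w=\alpha(e_S+\lambda e_G)$ with $0<\alpha<g(z)$ and $\lambda\in\R$. For every $\ep>0$ there is a laminate $\nu=(1-\theta)\delta_{z_1}+\theta\delta_{z_2}$ with barycenter $z$ and $z_1,z_2\in\cU$ such that
\[
|z_1-z-w|<\ep,\qquad\theta\,\cD(z_2)<\ep,\qquad\int d(z,\cdot)\dd\nu<2|w|+\ep.
\]
\end{lemma}

\begin{proof}
The case $w=0$ is trivial. Otherwise it suffices to find parameters along which
\begin{equation}\label{eq:limits}
\mu(z^*-z)\to-w,\qquad\mu\big(1+\log(1/q)+|v^*|+|a^*|+|b^*|\big)\to0.
\end{equation}
Indeed, we then take $z_1=z^\circ$ and obtain $z_2\in\cU$ by moving $z^*$ slightly towards $z$. By \eqref{eq:limsup} we can arrange $\cD(z_2)\le2|z^*-\hat z^*|+1$.

For $w=\beta e_F$, choose $q=1/(2c_v+1)$ and let $|V|\to\infty$ with $\beta V<0$. The cubic term in \eqref{eq:ab} vanishes, so $v^*,a^*,b^*$ are $O(|V|\log|V|)$. We have $E^*-E=c_0V^2+O(|V|)$ with $c_0>0$, and thus $F^*-F=c_0V^3+O(V^2)$. All other components of $z^*$ are $O(V^2)$. So $\mu=-\beta/(c_0V^3)$ gives \eqref{eq:limits}.

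For $w=\alpha(e_S+\lambda e_G)$, fix $V=\lambda-v$ and let $q\to0$. Then $v^*,P^*,a^*$ stay bounded and $b^*=O(\log(1/q))$. The components of $z^*$ other than $S^*$ and $G^*$ are $O(1/q)$, while
\[
S^*\sim-(c_v+1)\,\vr\,q^{-1}\log(1/q).
\]
So $\mu=\alpha/(S-S^*)$ gives \eqref{eq:limits}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:lam}]
(i) The lower bound follows from the triangle inequality. To prove finiteness, let $z\in\cU$. Fix $q$ so small that $P'=P-2kq/(1-q)$ is positive and $\Sigma(\vr,P')>S$. In \eqref{eq:split} take $\mu=2kq/(\vr(1-q)^2V^2)$ and let $V\to\infty$. The first five components of $z^\circ$ converge to $(\vr,m,K-2k,P',S)$. For large $V$ we thus have $k(z^\circ)<0<g(z^\circ)$, and the segment from $z$ to $z^\circ$ meets $\cB$. The intersection point and $z^*$ carry a laminate with barycenter $z$, so $\cD(z)<\infty$.

Next, let $\nu_0$ be almost optimal in the definition of $\cD(z)$. Contract it slightly towards $z$. By concavity of $k$ and $g$, the resulting laminate $\nu_1$ is supported in $\cU$, and its atoms are as close to those of $\nu_0$ as we wish. The same is true for its translate $\nu_1'$ with barycenter $z'$, if $z'$ is close to $z$. Composing laminates gives
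\[
\cD(z')\le\int\big(d(z',\cdot)+\cD\big)\dd\nu_1'.
\]
By \eqref{eq:limsup}, the right-hand side exceeds $\cD(z)$ by an arbitrarily small amount. Hence $\cD$ is upper semicontinuous.

(ii) In view of the construction of $\nu_1$, it suffices to prove the following. If $z_0\in\cB$ and $\ep>0$, then every $z\in\cU$ close enough to $z_0$ is the barycenter of a laminate $\nu$ in $\cU$ with
\[
\int d(z,\cdot)\dd\nu<2|z_0-\hat z_0|+2\ep,\qquad\int\cD\dd\nu<3\ep.
\]
Put $w=(1-\eta)(\hat z_0-z_0)$, where $\eta\in(0,1)$ satisfies $2\eta|z_0-\hat z_0|<\ep$. Then $z_0+w\in\cB$. By \eqref{eq:limsup}, we have $z+w\in\cU$ and $\cD(z+w)<\ep$ for all $z\in\cU$ close to $z_0$.

The $S$-component of $w$ is positive, so $w=w_1+w_2$ with $w_1=\alpha(e_S+\lambda e_G)$, $w_2=\beta e_F$ and $|w|=|w_1|+|w_2|$. Apply Lemma \ref{l:layer} to $z$ and $w_1$, and then to the atom near $z+w_1$ and $w_2$. The result has three atoms. One is so close to $z+w$ that $\cD<\ep$ there, by (i). Each of the other two contributes less than $\ep$ to $\int\cD\dd\nu$. Finally $\int d(z,\cdot)\dd\nu<2|w|+2\ep$.

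Part (iii) was proved in Lemma \ref{l:k}.
\end{proof}

\section{Proof of Theorem \ref{t:circle}}\label{s:circle}

Suppose first that the datum is constant. An admissible weak solution conserves the totals of mass, momentum and energy, and its total entropy is at least the initial one. The Cauchy--Schwarz inequality gives $\int\vr v^2\ge\vr^0(v^0)^2$, hence $\int p\le p^0$. Therefore
\[
\Sigma(\vr^0,p^0)\le\int\Sigma(\vr,p)\le\Sigma\Big(\vr^0,\int p\Big)\le\Sigma(\vr^0,p^0).
\]
Equality throughout forces $(\vr,v,p)=(\vr^0,v^0,p^0)$. This proves (i).

For (ii), we multiply $\vr$ and $p$ by a constant and apply a Galilean transformation, so that $\int\vr^0=1$ and $\int m^0=0$. We put $E_0=\int E^0$ and $S_0=\int S^0$.

\subsection{Relaxed solutions}

Let $\cV$ be the closed convex set of all $Z=(\vr,m,K,P,S)$ with
\[
\vr,K,P\ge0,\qquad m^2\le\vr K,\qquad S\le\Sigma(\vr,P).
\]
A quintuple of finite measures on $\T$ is called \emph{$\cV$-valued} if all its mollifications take values in $\cV$. This property is preserved by convex combinations and weak-$*$ limits. It implies that the densities of the absolutely continuous parts lie in $\cV$ almost everywhere. By \eqref{eq:Sbound}, it also implies that $\vr$ and $m$ are functions, and that $\int\vr\log\vr$, $\int m^2/\vr$ and the total variation of $Z$ are bounded in terms of $\int\vr$, $\int E$ and $\int S$.

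\begin{definition}
A relaxed solution is a weakly-$*$ measurable family $Z(t)$, $t>0$, with the following properties. It solves the first two equations of \eqref{eq:lin}. For almost every $t$ it is $\cV$-valued, with $\int S=S_0$ and $\int E\le E_0$. As $t\to0$ outside a null set, it converges weakly-$*$ to $Z^0=(\vr^0,m^0,\vr^0(v^0)^2,p^0,S^0)$.

We say that $Z(t)$ is in equilibrium if $K=m^2/\vr$, $S=\Sigma(\vr,P)$ and $P=\vt(t)\vr$ for a number $\vt(t)$.
\end{definition}

\begin{propo}\label{p:chain}
Every normalized finite energy datum has a relaxed solution such that:
\begin{itemize}
\item[(i)] for almost every $t$, $S(t)$ is a function and $\int E(t)=E_0$;
\item[(ii)] if $Z(t)$ is in equilibrium for almost every $t$ in some interval $(0,T)$, then the datum is constant.
\end{itemize}
\end{propo}

\subsection{Proof of Proposition \ref{p:chain}}

\subsubsection{The particle chain}

Let $X^0$ be the generalized inverse of $x\mapsto\int_0^x\vr^0$. It is increasing, satisfies $X^0(y+1)=X^0(y)+1$, and pushes $\dd y$ forward to $\vr^0\dd x$. The absolutely continuous part of $\partial_yX^0$ is $\tau^0=1/\vr^0(X^0)$. Put $u^0=v^0\circ X^0$ and $s^0=s(\vr^0,p^0)\circ X^0$, so that $u^0\in L^2(\T)$ and $s^0\in L^1(\T)$.

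As functions of specific volume and entropy, the temperature and the pressure are
\[
\Theta(\tau,s)=(e^s/\tau)^{1/c_v}\qquad\text{and}\qquad\Theta(\tau,s)/\tau.
\]
Both are convex in $(\tau,s)$ and decreasing in $\tau$.

For $h=1/N$, let $s_i$ and $\dot x_i(0)$ be the means of $s^0$ and $u^0$ over $[ih,(i+1)h)$, and let $x_i(0)=X^0(ih)$. We solve
\[
h\ddot x_i=p_{i-1}-p_i,\qquad p_i=\frac{\Theta(\tau_i,s_i)}{\tau_i},\qquad\tau_i=\frac{x_{i+1}-x_i}h,\qquad x_{i+N}=x_i+1.
\]
The energy $\sum_{i=1}^Nh(\half\dot x_i^2+c_v\Theta(\tau_i,s_i))$ is conserved. It keeps each $\tau_i$ away from zero, so the solution is global. This energy is at most $E_0$ by Jensen's inequality, and it tends to $E_0$ by Lebesgue's differentiation theorem and Fatou's lemma.

Let $X_h,u_h,\tau_h,p_h,s_h$ be the step functions of $y$ with values $x_i,\dot x_i,\tau_i,p_i,s_i$ on $[ih,(i+1)h)$. The functions $X_h$ are locally bounded, monotone in $y$, and uniformly Lipschitz in $t$ with values in $L^2(0,1)$. Along a subsequence, $X_h\to X$ in $C([0,T];L^2(0,1))$ for every $T$, and $u_h\rightharpoonup u=\partial_tX$. The piecewise linear interpolants of the $x_i$ have the same limit, and $s_h\to s^0$ in $L^1$.

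In Eulerian coordinates, define
\[
(\vr_h,m_h,K_h)=\sum_ih\,(1,\dot x_i,\dot x_i^2)\,\delta_{x_i},\qquad(\tilde\vr_h,P_h,S_h)=\Big(\frac1{\tau_i},\,p_i,\,\frac{s_i}{\tau_i}\Big)\ \text{ on }(x_i,x_{i+1}).
\]
Then $(\vr_h,m_h,K_h,P_h)$ solves the first two equations of \eqref{eq:lin} exactly, and $S_h=\Sigma(\tilde\vr_h,P_h)$. We pass to a weak-$*$ limit $Z$. Since $\vr_h$ and $\tilde\vr_h$ have the same limit, $Z(t)$ is $\cV$-valued for almost every $t$. Moreover $\int E(t)=E_0$, and
\begin{equation}\label{eq:push}
(\vr,m,S)(t)=X(t,\cdot)_\#\big((1,u,s^0)\dd y\big).
\end{equation}
In particular $S(t)$ is a function with integral $S_0$. Also $X(t,\cdot)$ is strictly increasing, and the absolutely continuous part of $\partial_yX$ is $\tau=1/\vr(t,X)$.

As $t\to0$, the measures $\vr$ and $S$ converge to their initial values by \eqref{eq:push}, and so does $m$ by the momentum equation. If $(K',P')$ is a limit point of $(K,P)(t)$, then $(\vr^0,m^0,K',P',S^0)$ is $\cV$-valued. Hence $K'\ge\vr^0(v^0)^2$ and $P'\ge p^0$. Since $\int(\half K'+c_vP')=E_0$, both are equalities. So $Z$ is a relaxed solution satisfying (i).

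\subsubsection{Rigidity of equilibrium}

Assume that $Z(t)$ is in equilibrium for almost all $t\in(0,T)$. By \eqref{eq:push} we have $\Theta(\tau,s^0)=\vt(t)$, that is,
\[
\tau(t,y)=\frac{\alpha(t)}{r(y)},\qquad\alpha=\vt^{-c_v},\qquad r=e^{-s^0}.
\]
Since $c_v\vt\le E_0$ and $\int\tau\dd y\le1$, the function $1/r$ is integrable and $\alpha$ is bounded above and below by positive constants. Furthermore, weakly in $t$,
\[
\int u_h^2\dd y=\int K_h\rightharpoonup\int\frac{m^2}\vr=\int u^2\dd y,\qquad\int p_h\tau_h\dd y=\int P_h\rightharpoonup\vt.
\]
In particular $u_h\to u$ strongly in $L^2((0,T)\times\T)$. We shall exclude first a concentration of $p_h$ and then a singular part of $\partial_yX$, which would be a vacuum.

Let $0\le\chi\in C_c^\infty(0,T)$, and let $Y(t,y)$ be smooth with $Y-y$ periodic. Testing the equations of motion with $\chi(X_h-Y)$ gives
\[
\iint\chi\,p_h\frac{Y(t,y+h)-Y(t,y)}h=\iint\chi\,p_h\tau_h+\iint u_h\,\partial_t\big(\chi(X_h-Y)\big).
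\]
The choice $Y=y$ shows that $p_h$ is locally bounded in $L^1$. Let the measure $\pi$ be its limit along a further subsequence. Then $\partial_tu+\partial_y\pi=0$ and
\[
\iint\chi\,\partial_yY\dd\pi=\int\chi\vt\dd t+\iint u\,\partial_t\big(\chi(X-Y)\big).
\]
Let $Y_{\ep,\delta}$ be the mollification of $X$ at scale $\ep$ in $t$ and at scale $\delta$ in $y$. We obtain
\begin{equation}\label{eq:virial}
\lim_{\ep\to0}\lim_{\delta\to0}\iint\chi\,\partial_yY_{\ep,\delta}\dd\pi=\int\chi\vt\dd t.
\end{equation}

The pressure is convex in $(\tau,s)$, and $\tau_h\rightharpoonup\partial_yX$. We mollify, apply Jensen's inequality, let $h\to0$ and remove the mollification. This gives
\[
\pi=\frac{\vt r}\alpha+\pi'\qquad\text{with a measure }\pi'\ge0.
\]
For $\psi\in C_c^\infty(0,T)$, let $\pi[\psi]$ be the measure on $\T$ obtained by integrating $\psi\pi$ in time. Its derivative is $-\int\psi''X\dd t$, so $\pi[\psi]$ is a Lipschitz function. Denoting mollifications by subscripts, we have $\partial_yY_{\ep,\delta}\ge\alpha_\ep\,(1/r)_\delta$. The inner limit in \eqref{eq:virial} is therefore at least
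\[
\int\frac{\pi[\chi\alpha_\ep]}r\dd y\ \ge\ \int\chi\vt\,\frac{\alpha_\ep}\alpha\dd t+(\operatorname{ess\,inf}\alpha)\int\frac{\pi'[\chi]}r\dd y.
\]
Letting $\ep\to0$, we conclude that $\pi'=0$. Thus $r$ is a multiple of $\pi[\chi]$, and so it is Lipschitz. As $1/r$ is integrable, $r$ has no zeros.

Since $r$ is continuous, the left-hand side of \eqref{eq:virial} can now be computed exactly. It equals
\[
\int\chi\vt\dd t+\int\frac{\chi\vt}\alpha\int_\T r\dd(\partial_yX)^{\rm sing}\dd t.
\]
Hence $\partial_yX$ has no singular part for almost every $t$. It follows that $\alpha(t)\int1/r=1$, so $\alpha$ is constant and $\partial_yu=\partial_t\partial_yX=0$. The total momentum vanishes, so $u=0$. Finally $\partial_y\pi=0$ shows that $r$ is constant. Thus $Z$ is constant on $(0,T)\times\T$, and so is $Z^0$. This proves Proposition \ref{p:chain}.

\subsection{Saving energy}

Let the datum be non-constant and let $Z$ be given by Proposition \ref{p:chain}. We use the weakly continuous representative of $(\vr,m)$. There are times $t_j\downarrow0$, outside all exceptional null sets, at which $Z$ is not in equilibrium. Define $\vt_j>0$ by
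\[
\int\Sigma\big(\vr(t_j),\vt_j\vr(t_j)\big)=S_0.
\]
By \eqref{eq:jensen} we have $\vt_j\le\int P(t_j)$, with equality only if $P=\vt_j\vr$ and $S=\Sigma(\vr,P)$ at time $t_j$. Also $K\ge m^2/\vr$. As $Z(t_j)$ is not in equilibrium, the finite energy datum with density $\vr(t_j)$, momentum $m(t_j)$ and pressure $\vt_j\vr(t_j)$ has total entropy $S_0$ and total energy $E_j<E_0$.

Let $Z^j$ equal $Z$ before $t_j$, and afterwards the relaxed solution which Proposition \ref{p:chain} provides for this new datum. Density and momentum are weakly continuous at $t_j$, so $Z^j$ is a relaxed solution for the original datum. The $Z^j$ are uniformly bounded as measures. Hence $\sum_{j\ge1}2^{-j}Z^j$ is a relaxed solution too, and from now on we call it $Z$. It satisfies
\begin{equation}\label{eq:saved}
\int E(t)=E_0-\sigma(t),\qquad\sigma(t)=\sum_{t_j<t}2^{-j}(E_0-E_j).
\end{equation}
The function $\sigma$ is positive and non-decreasing, and it tends to zero as $t\to0$.

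\subsection{Construction of the subsolution}

Let $\psi(t,\cdot)$ be the periodic function of mean zero with $\psi_{xx}=\vr-1$. Then
\[
\psi_{tx}=-m,\qquad\psi_{tt}=K+P-\int(K+P).
\]
The functions $\vr(t)$ and $m(t)$ are equi-integrable and weakly continuous in $t$. So $\psi$, $\psi_x$ and $\psi_t$ are bounded and continuous.

Let $(\chi_n)_{n\in\mathbb Z}$ be a smooth partition of unity on $(0,\infty)$ with $\operatorname{supp}\chi_n\subset(2^{n-1},2^{n+1})$. Let $Z_n$ and $\psi_n$ be space-time mollifications at a scale $\ep_n<2^{n-2}$. The smooth function $\tilde Z=\sum\chi_nZ_n$ has values in $\cV$ and converges weakly-$*$ to $Z^0$ as $t\to0$. It satisfies $\int\tilde S=S_0$ and, by \eqref{eq:saved}, $\int\tilde E\le E_0-\sigma(t/2)$.

Let $\ell:(0,\infty)\to(0,1)$ be a smooth function, to be chosen below. Put
\[
\omega=\ell^2+(\ell')^2+(\ell'')^2,\qquad\phi=(1-\ell^2)\sum_n\chi_n\psi_n,
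\]
and define errors $e_1,e_2$ by
\[
-\phi_{tx}=(1-\ell^2)\tilde m+e_1,\qquad\phi_{tt}=(1-\ell^2)\Big(\tilde K+\tilde P-\int(\tilde K+\tilde P)\Big)+e_2.
\]
Since $\sum\chi_n'=0$, we may replace $\psi_n$ by $\psi_n-\psi$ in all terms containing a derivative of $\chi_n$. These terms involve at most first derivatives of $\psi_n-\psi$, so they tend to zero uniformly as $\ep_n\to0$. The remaining terms are $O(\ell|\ell'|)$ in $e_1$ and $O(\omega)$ in $e_2$. Given $\ell$, we can therefore choose the $\ep_n$ so that
\[
e_1^2/\ell^2+|e_2|\le C\omega,
\]
with $C$ independent of $\ell$. We now set
\begin{align*}
\vr&=(1-\ell^2)\tilde\vr+\ell^2,&m&=(1-\ell^2)\tilde m+e_1,\\
K&=(1-\ell^2)\tilde K+e_2+2C\omega,&P&=(1-\ell^2)\tilde P+\ell^2e^{S_0/c_v}+\beta(t),\\
S&=(1-\ell^2)\tilde S+\ell^2S_0,
\end{align*}
where $\beta(t)$ is determined by $\int E=E_0$. Then $c_v\beta\ge\sigma(t/2)-C'\omega$, with $C'$ independent of $\ell$. We take $\ell=\sum c_n\chi_n$ with $c_n>0$ so small that $C'\omega(t)<\sigma(t/2)$ for all $t$. Thus $\beta>0$.

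We have $\vr=1+\phi_{xx}$ and $m=-\phi_{tx}$, and $K+P-\phi_{tt}$ depends only on $t$. So the first two equations of \eqref{eq:lin} hold. Since $\int E$ and $\int S$ are constant, the functions
\[
F=-\int_0^x\partial_tE,\qquad G=-\int_0^x\partial_tS
\]
are periodic, and the other two equations hold as well. By convexity and homogeneity,
\[
m^2/\vr\le(1-\ell^2)\tilde K+e_1^2/\ell^2<K.
\]
By concavity of $\Sigma$ and the identity $\Sigma(1,e^{S_0/c_v})=S_0$, we have $S\le\Sigma(\vr,P-\beta)<\Sigma(\vr,P)$.

So $z=(\vr,m,K,P,S,F,G)$ is smooth with values in $\cU$, and $\cD(z)$ is locally bounded. Its part $\bU$ is bounded in $L^\infty(0,\infty;L^1(\T))$. As $t\to0$, both $\omega$ and $\beta$ tend to zero, which gives \eqref{eq:attain}. Thus $z$ is a subsolution with $\Omega=(0,\infty)\times\T$. Theorem \ref{t:ci} and \eqref{eq:slice} complete the proof of Theorem \ref{t:circle}.

\section{Proof of Theorem \ref{t:line}}\label{s:line}

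Throughout this section $c=c_v-\frac12>0$. After rescaling $(t,x)$, the datum is constant on $x<-1$ and on $x>1$. The subscripts $\pm$ denote values at these two end states. In particular, $F_\pm$ and $G_\pm$ are their energy and entropy fluxes.

\subsection{Reduction to two integral conditions}

For a triple $A=(\vr,m,\Pi)$ put $p(A)=\Pi-m^2/\vr$, and let $\cP$ be the open convex cone $\{\vr>0,\ p(A)>0\}$. On $\cP$ we define
\[
\vt(A)=p(A)/\vr,\qquad E[A]=\half\Pi+c\,p(A),\qquad\Sigma[A]=\Sigma(\vr,p(A)).
\]
The datum corresponds to $A^0=(\vr^0,m^0,\vr^0(v^0)^2+p^0)$. By a \emph{flow} we mean a solution of
\[
\partial_t\vr+\partial_xm=0,\qquad\partial_tm+\partial_x\Pi=0
\]
with values in a compact subset of $\cP$, which equals $A_\pm$ for large $\pm x$, uniformly on bounded time intervals. Its excess energy and excess entropy are
\[
\cE(t)=\int_\R\big(E[A]-E^0\big)+t(F_+-F_-),\qquad\cS(t)=\int_\R\big(\Sigma[A]-S^0\big)+t(G_+-G_-).
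\]

To turn a flow into a subsolution, we choose $P$ and $S$ on an interval $|x|<R$ outside which $A=A_\pm$. We give them the values of the end states elsewhere and put $K=\Pi-P$, so that $E=\half\Pi+cP$. The fluxes
\begin{equation}\label{eq:flux}
F=F_--\partial_t\int_{-\infty}^x(E-E^0),\qquad G=G_--\partial_t\int_{-\infty}^x(S-S^0)
\end{equation}
take the correct values for $x>R$ provided that
\begin{equation}\label{eq:bal}
\int_\R(E-E^0)=-t(F_+-F_-),\qquad\int_\R(S-S^0)=-t(G_+-G_-).
\end{equation}

\begin{lemma}\label{l:bal}
Assume that a flow satisfies, at time $t$,
\begin{equation}\label{eq:good}
0<\cE<c\min_xp(A),\qquad2c_v\,\cE<c\,\cS\min_x\vt(A).
\end{equation}
Let $R\ge1$ be as above. On $|x|<R$ put $P=p(A)-\kappa_1$ and $S=\Sigma(\vr,P)-\kappa_2$, with numbers $\kappa_1,\kappa_2$ determined by \eqref{eq:bal}. Then $P$, $\kappa_1$ and $\kappa_2$ are positive.
\end{lemma}

\begin{proof}
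We have $0<\kappa_1=\cE/(2cR)<p(A)/2$. Hence $\Sigma[A]-\Sigma(\vr,P)\le2c_v\kappa_1/\vt(A)$, and
\[
2R\kappa_2\ge\cS-\frac{2c_v\cE}{c\min_x\vt(A)}>0.\qedhere
\]
\end{proof}

We shall construct a smooth flow satisfying \eqref{eq:good} for all $t>0$. Near $t=0$ we need a more careful choice of $P$ and $S$ to make the fluxes integrable.

\subsection{Short times}\label{ss:short}

\subsubsection{Free streaming}

Let $\eta$ be a smooth, even, compactly supported probability density with variance $1$. For small $\ep_0>0$, the function $A^0-\ep_0(1,0,1)$ has values in a compact subset of $\cP$. Write it as $(n,nw,n(w^2+\sigma^2))$ with $\sigma>0$, and put
\[
f(x,\xi)=\ep_0\eta(\xi)+\frac{n(x)}{\sigma(x)}\,\eta\Big(\frac{\xi-w(x)}{\sigma(x)}\Big),\qquad A^f(t,x)=\int(1,\xi,\xi^2)f(x-t\xi,\xi)\dd\xi.
\]
This is a flow. The substitution $y=x-t\xi$ shows that it is smooth for $t>0$. As $t\to0$, it converges to $A^0$ at every Lebesgue point of $A^0$. Moreover $\partial_t\Pi^f$ is the $x$-derivative of the bounded function $-\int\xi^3f(x-t\xi,\xi)\dd\xi$.

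Let $I=(-2,2)$. Choose times $t_1>t_2>\dots$ with $t_j\le4^{-j}$ and
\[
\int_I\sup_{0<t\le t_j}|A^f(t,x)-A^0(x)|\dd x\le4^{-j}.
\]
Let $(\chi_j)$ be a smooth partition of unity on $(0,t_2)$, where $\chi_j$ increases from $0$ to $1$ on $[t_{j+2},t_{j+1}]$ and decreases to $0$ on $[t_{j+1},t_j]$. Define
\[
\ell=\sum2^{-j}\chi_j,\qquad\bar A=\sum\chi_jA^f(t_j,\cdot),\qquad\omega=\sum\chi_j\max_{t_{j+2}\le t'\le t_j}|A^f(t',\cdot)-A^f(t_j,\cdot)|.
\]
Then $\ell$ is non-decreasing, $\omega$ is bounded and continuous, and
\begin{equation}\label{eq:omega}
|A^f-\bar A|\le\omega,\qquad t+\int_I\big(\omega+|\bar A-A^0|\big)\le C\ell^2.
\end{equation}
Each $\chi_j$ has variation at most $2$, and $\partial_t\bar A=\sum\chi_j'(A^f(t_j,\cdot)-A^0)$. So $\ell'$, $\partial_t\bar A$ and $\partial_t\omega$ are integrable on $(0,t_2)\times I$.

\subsubsection{The heat engine}

Since $\vt^0$ is not constant, the functions $1$ and $1/\vt^0$ are linearly independent on $I$. For a large number $N$ we can thus choose $\zeta\in C_c^\infty(I)$ with
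\[
c_v\int\zeta=4c,\qquad c_v\int\frac\zeta{\vt^0}=4N.
\]
Let $B''=\ell$ with $B(0)=B'(0)=0$, and put
\[
A=A^f+(B\zeta'',\,-B'\zeta',\,\ell\zeta),\qquad\tilde A=\bar A+(0,0,\ell\zeta).
\]
We work on $(0,T_0]$, where $T_0$ is small depending on $N$. Constants in $O(\cdot)$ may depend on $N$, but those denoted by $C$ or $L$ do not.

Both $A$ and $\tilde A$ take values in a compact convex subset of $\cP$ which is independent of $N$. Let $L$ be a Lipschitz constant of $\log p(\cdot)$ on this set. The function $A$ is a smooth flow, equal to $A_\pm$ outside $I$, and $|A-\tilde A|\le\omega+O(\ell^2)$. We have $\partial_\Pi E[A]=c_v$ and $\partial_\Pi\Sigma[A]=c_v/\vt(A)$. So \eqref{eq:omega} gives
\[
\cE=4c\,\ell+O(\ell^2),\qquad\cS=4N\ell+O(\ell^2).
\]
For large $N$ and small $T_0$, condition \eqref{eq:good} therefore holds on $(0,T_0]$.

On $I$ we now put
\begin{equation}\label{eq:PS}
P=e^{-L\omega}p(\tilde A)-\kappa_1(t),\qquad S=\Sigma[\tilde A]-N\omega-\kappa_2(t),
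\end{equation}
with $\kappa_1,\kappa_2$ determined by \eqref{eq:bal}. The same expansion gives $\kappa_1=\ell+O(\ell^2)$ and $\kappa_2=N\ell+O(\ell^2)$. By the choice of $L$ we have $p(A)\ge e^{-L\omega}p(\tilde A)-O(\ell^2)$. Consequently
\[
P\ge\frac1C,\qquad\frac\ell2\le k=p(A)-P\le C(\omega+\ell),\qquad g=\Sigma(\vr,P)-S\ge\Big(\frac N2-C\Big)(\omega+\ell).
\]
We fix $N$ so large that \eqref{eq:star} holds as well.

Differentiating \eqref{eq:bal} shows that $\kappa_1'$ and $\kappa_2'$ are integrable. Hence $\partial_tP$ and $\partial_tS$ are integrable on $(0,T_0)\times I$. Also $\partial_t\Pi=\partial_t\Pi^f+\ell'\zeta$. It follows that the fluxes \eqref{eq:flux} are integrable on $(0,T_0)\times I$. By Proposition \ref{p:lam}(iii), so is $\cD(z)$.

\subsection{Large times}

\subsubsection{Extension of the flow}

If $\vt_-\ne\vt_+$, we continue $A$ beyond $T_0$ by free streaming from $A(T_0,\cdot)$.

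If $\vt_-=\vt_+=\bar\vt$, we continue $(\vr,m)$ by Proposition \ref{p:nishida} and put $\Pi=m^2/\vr+\bar\vt\vr$ for $t>T_0$. In this case consider
\[
\cH=\bar\vt\,\cS-\cE.
\]
It is positive on $(0,T_0]$ by \eqref{eq:good}. It does not decrease at $T_0$, because $p\mapsto\bar\vt\,\Sigma(\vr,p)-c_vp$ is maximal at $p=\bar\vt\vr$. It does not decrease afterwards, by the inequality in Proposition \ref{p:nishida} and conservation of mass. So $\cH\ge h_0>0$ for $t\ge T_0/4$.

In both cases we next make the flow smooth. Write $A=(\phi_{xx},-\phi_{tx},\phi_{tt})$ with $\phi\in C^1$, and replace $\phi$ by
\[
\phi+\sum_n\chi_n(t)\,\xi_n(x)\,(\phi_n-\phi).
\]
Here the $\chi_n\ge0$ form a locally finite family in $C_c^\infty(T_0/2,\infty)$, whose sum is at most $1$ and equals $1$ for $t\ge3T_0/4$. The function $\phi_n$ is a mollification of $\phi$ at scale $\ep_n$. The cut-off $\xi_n$ equals $1$ on a neighbourhood of the region where $A$ differs from the end states, for $t$ near $\operatorname{supp}\chi_n$. Outside that region $\phi$ is a quadratic polynomial.

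The new triple is smooth. For small $\ep_n$ it is uniformly as close as we wish to $A+\sum\chi_n(A_n-A)$, where $A_n$ is the mollification of $A$. In particular it is a flow. The original $A$ is continuous in time with values in $L^1_{\rm loc}$, except for a possible jump of $\Pi$ at $T_0$, and $\cH$ is concave in $\Pi$. In the case $\vt_-=\vt_+$ we can therefore keep $\cH\ge h_0/2$ for $t\ge T_0/4$. We denote the smooth flow and its potential again by $A$ and $\phi$.

\subsubsection{The end states as heat reservoirs}

There are smooth functions $Q_\pm(t)$, vanishing for $t\le T_0/4$, such that \eqref{eq:good} holds with a uniform margin on $[T_0/4,\infty)$ when $(\cE,\cS)$ is replaced by
\begin{equation}\label{eq:bath}
\Big(\cE+Q_-+Q_+,\ \ \cS+\frac{Q_-}{\vt_-}+\frac{Q_+}{\vt_+}\Big).
\end{equation}
To see this, make the first entry equal to a small constant $e_0>0$. If $\vt_-\ne\vt_+$, we can also make the second entry equal to $1$. If $\vt_-=\vt_+$, the second entry is $(\cH+e_0)/\bar\vt\ge h_0/(2\bar\vt)$. Since $p(A)$ and $\vt(A)$ are bounded below, \eqref{eq:good} follows for small $e_0$. We then cut off $Q_\pm$ on $[T_0/4,T_0/2]$. This is allowed because \eqref{eq:good} already holds there and is a convex condition on $(\cE,\cS)$.

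It remains to realize the change \eqref{eq:bath}. Write $Q_+=\sum_{n\ge1}Q_n$ as a locally finite sum of smooth compactly supported functions. Given $\ep>0$, choose $B_n\in C_c^\infty(0,\infty)$, vanishing before the support of $Q_n$, such that
\[
|c_vB_n''-Q_n|\le2^{-n}\ep.
\]
Such a function is obtained by integrating twice and cutting off on a very long time scale. Fix $\zeta_0\in C_c^\infty(1,2)$ with integral $1$, and add
\[
B_n(t)\,L_n^{-1}\zeta_0(x/L_n)
\]
to $\phi$. For large $L_n$ this term is supported where $A=A_+$. It changes $\Pi$ by $B_n''\zeta_0(x/L_n)/L_n$, and it changes $\vr$ and $m$ by $O(L_n^{-2})$. So $\cE$ changes by $c_vB_n''+O(1/L_n)$, and $\cS$ changes by $c_vB_n''/\vt_++O(1/L_n)$.

We let $L_n$ grow so fast that these terms have disjoint supports and that all errors, including the uniform change of $A$, are below $2^{-n}\ep$. We treat $Q_-$ in the same way on the left. Only finitely many terms are active on each bounded time interval. For small $\ep$ we obtain a smooth flow which is unchanged for $t\le T_0/4$ and satisfies \eqref{eq:good} for all $t>0$.

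\subsection{Conclusion}

Choose a smooth non-decreasing function $R(t)$, equal to $2$ for $t\le T_0/8$, such that $A=A_\pm$ for $\pm x\ge R(t)$. Let $\Omega=\{t>0,\ |x|<R(t)\}$. Define $(P,S)$ by \eqref{eq:PS} for $t\le T_0/16$ and by Lemma \ref{l:bal} for $t\ge T_0/8$. In between, use a convex combination of the two with a smooth weight depending on $t$. This preserves \eqref{eq:bal} and the positivity of $P$, $k$ and $g$.

With the fluxes \eqref{eq:flux} we obtain a solution $z$ of \eqref{eq:lin}. It equals the end states outside $\overline\Omega$, and it is continuous on $\Omega$ with values in $\cU$. For $t$ in a compact subset of $(0,\infty)$, these values stay in a compact subset of $\cU$. Together with Section \ref{ss:short}, this shows that $z$ and $\cD(z)$ are integrable on $\Omega\cap\{t<T\}$ for every $T$. Finally $\bU$ is bounded on bounded time intervals, and $\bU(t)-\bU^0\to0$ in $L^1$ by \eqref{eq:omega}. So $z$ is a subsolution, and Theorem \ref{t:line} follows from Theorem \ref{t:ci} and \eqref{eq:L1}.

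\end{document}
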